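\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Subgroup tameness and undecidability]{Subgroup tameness and undecidability in free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the convex hull of a finitely generated subgroup $H$ of a hyperbolic free-by-cyclic group lies near $H$ and finitely many $H$-orbits of rays, each coming from a fibre or semi-fibre of a sub-mapping torus. In particular, $H$ is quasi-convex if and only if it has finite height. For fully irreducible monodromy this proves the subgroup tameness conjecture, after a correction which we show to be necessary. We also construct free-by-cyclic groups which have undecidable subgroup membership problem and are not effectively coherent. They are one-relator groups, and some are hyperbolic.
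\end{abstract}

\maketitle

\section{Introduction}

To a monomorphism $\psi\colon\F\to\F$ of a free group one associates its \emph{mapping torus}
\[
M(\psi)=\langle \F,t\mid t^{-1}ft=\psi(f),\ \forall f\in\F\rangle.
\]
This group is \emph{free-by-cyclic} if $\psi$ is onto, and \emph{\{fg free\}-by-cyclic} if in addition $\F$ has finite rank. By a \emph{sub-mapping torus} of a group we mean a subgroup isomorphic to the mapping torus of a non-trivial finitely generated free group. That free group is a \emph{fibre} of the subgroup if the monomorphism is onto, and a \emph{semi-fibre} otherwise.

Mapping tori of free groups are coherent by Feighn--Handel \cite{FH99}. Linton \cite{Li25} proved that a finitely generated one is hyperbolic relative to its maximal sub-mapping tori, and that all its finitely generated subgroups are relatively quasi-convex. This does not see inside the sub-mapping tori: when $\F$ has finite rank, the only peripheral subgroup is the whole group. In that case earlier results concern special subgroups or special monodromies. Quasi-convexity of subgroups of the fibre was studied by Mitra \cite{Mi99}, Mj--Rafi \cite{MR18} and Ghosh \cite{Gh17}, and Nguyen \cite{Ng26} computed the distortion of all finitely generated subgroups when $\psi$ grows linearly.

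For hyperbolic free-by-cyclic groups, our main theorem replaces the peripheral cosets in Linton's theorem by rays. A \emph{degenerate pair} for a subgroup $H\leqslant G$ consists of a non-trivial finitely generated free subgroup $K\leqslant H$ and an element $s\in G$ such that $sKs^{-1}\leqslant K$ and no positive power of $s$ lies in $H$. Then $\langle K,s\rangle$ is a sub-mapping torus with fibre or semi-fibre $K$.

\begin{theorem}\label{main}
Let $G$ be a hyperbolic group which is virtually free-by-cyclic and let $H\leqslant G$ be finitely generated. There are degenerate pairs $(K_1,s_1),\dots,(K_n,s_n)$ for $H$, with $n\geqslant0$, such that all geodesics of $G$ with endpoints in $H$ lie within a uniformly bounded distance of
\[
H\cup\bigcup_{i=1}^n H\{s_i^k\mid k\geqslant0\}.
\]
Moreover, the following are equivalent:
\begin{enumerate}
\item $H$ is quasi-convex.
\item $H$ has finite height.
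\item There is no degenerate pair for $H$.
\end{enumerate}
\end{theorem}

Recall that $H$ has \emph{finite height} if there is a bound on the number of distinct cosets $g_iH$ for which $\bigcap_i g_iHg_i^{-1}$ is infinite. Swarup asked whether (2) implies (1) in every hyperbolic group \cite[Question 1.8]{Be04}. None of the rays is spurious: if $1\neq c\in K_i$, then the axis of $s_i^kcs_i^{-k}\in H$ passes uniformly close to $s_i^k$. The theorem is an analogue of the description of convex cores of hyperbolic 3-manifolds given by tameness and Canary's covering theorem \cite{Ca96}.

We do not treat non-hyperbolic groups in Theorem~\ref{main}. A hyperbolic mapping torus of a reducible, non-surjective monomorphism is covered if it is virtually special \cite{KL24}, and we do not know whether this always holds.

\subsection{Fully irreducible monodromy}

Let $\F$ have finite rank. A monomorphism $\psi$ is \emph{fully irreducible} if no positive power of it maps a proper non-trivial free factor into a conjugate of itself. Suppose that this holds and that $M(\psi)$ is hyperbolic. The subgroup tameness conjecture \cite[Conjecture 1.3]{Li25}, also posed by Abdenbi--Wise \cite[Problem 1.5]{AW23}, predicts that a finitely generated subgroup is either quasi-convex or is a fibre or semi-fibre of a finite index subgroup. We prove it with `is' replaced by `contains'.

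\begin{corollary}\label{cor:irreducible}
Let $\F$ have finite rank and let $\psi$ be a fully irreducible monomorphism with $G=M(\psi)$ hyperbolic. For each finitely generated $H\leqslant G$, exactly one of the following holds:
\begin{enumerate}
\item $H$ has infinite index and contains a fibre or semi-fibre $K$ of a finite index subgroup of $G$. If $K$ is a fibre, then $K$ has finite index in $H$.
\item $H$ is quasi-convex.
\end{enumerate}
The distortion of $H$ is at most exponential, so membership in $H$ is decidable. The group $G$ is LERF if and only if no finite index subgroup has a semi-fibre.
\end{corollary}

The change of wording is forced.

\begin{proposition}\label{prop:counterexample}
If $\psi$ in Corollary~\ref{cor:irreducible} is not onto, then $G$ has a finitely generated subgroup which is neither quasi-convex nor commensurable with a fibre or semi-fibre of a finite index subgroup.
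\end{proposition}

An example of such a $\psi$ is $a\mapsto ab$, $b\mapsto ba$, see \cite{Mu20}.

\subsection{The membership problem and one-relator groups}

Without irreducibility, subgroups can have Ackermannian distortion, by Dison--Riley \cite{DR13} and, in the hyperbolic case, Brady--Dison--Riley \cite{BDR13}. It has been open whether mapping tori of free groups have decidable subgroup membership problem, and whether they are \emph{effectively coherent}, meaning that a presentation of a subgroup can be computed from generators; see \cite[Section 1]{Li25}. The same questions have been open for one-relator groups, where Gray \cite{Gr20} showed that submonoid membership can be undecidable. We answer all of them in the negative. We write $x^y=y^{-1}xy$.

\begin{theorem}\label{thm:membership}
Let $u=a\cdots b$ and $v=b\cdots a$ be positive words in $a,b$ in which each letter occurs equally often in $u$ as in $v$. The one-relator group
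\[
G_{u,v}=\big\langle a,z \;\big|\; u\big(a,a^{(a^z)}\big)=v\big(a,a^{(a^z)}\big)\big\rangle
\]
is \{fg free\}-by-cyclic, contains a finitely generated free subgroup in which membership is undecidable, and is not effectively coherent. Moreover:
\begin{enumerate}
\item $G_{ab,ba}$ is the hydra group $F_3\rtimes_\psi\Z$ of \cite{DR13}, where $\psi(a_1)=a_1$, $\psi(a_2)=a_2a_1$ and $\psi(a_3)=a_3a_2$.
\item If $u=\prod_{i=1}^9a^ib^i$ and $v=\prod_{i=1}^9b^ia^i$, then $G_{u,v}$ is hyperbolic.
\end{enumerate}
\end{theorem}

So there is no recursive bound on distortion in the setting of Theorem~\ref{main}. Rank three is the least possible in (1): the groups $F_2\rtimes\Z$ are 3-manifold groups, where membership is decidable \cite{FW16}.

The closest earlier work is Kazachkov's proof \cite{Ka26} that membership is undecidable in all incoherent right-angled Artin groups. He encodes Conway-type arithmetic maps in cylinders covering a torus, obtains an undecidable double coset $V\cdot L$ with $L$ free of rank two, and extends the centraliser of $L$. Our proof has the same outline. What is new is that $L$ can be taken to be cyclic, and this is what keeps us among free-by-cyclic and one-relator groups.

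\subsection{Summary of the article}

Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:approx} we exhaust the Stallings graph of $H\cap\F$ by finite graphs which are invariant under $\psi$ up to a bounded error. This is a two-sided version of Feighn--Handel tightening \cite{FH99}. In Section~\ref{sec:good} we count paths in the densely branching parts of these graphs, and obtain finite subsets of $H\backslash G$ which are almost invariant under a sub-mapping torus. The count is in the spirit of the theorem of Bestvina--Feighn--Handel on subgroups carrying a leaf \cite[Proposition 2.4]{BFH97}. In Section~\ref{sec:narrow} we turn these subsets into degenerate pairs. In Section~\ref{sec:hull} we show that geodesics avoid the rest of the graph and prove Theorem~\ref{main}. Section~\ref{sec:irreducible} treats fully irreducible monodromy. Section~\ref{sec:membership} proves Theorem~\ref{thm:membership} and is independent of the others.

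\section{Preliminaries}\label{sec:prelim}

\subsection{Sub-mapping tori}

We use the following from \cite[Theorem 1.1 and Corollary 4.10]{Li25}.

\begin{theorem}[Linton]\label{thm:Linton}
Let $G$ be a finitely generated non-free subgroup of a free-by-cyclic group $\F\rtimes\Z$. There is a finite collection $\mathcal P$ of sub-mapping tori of $G$ such that every sub-mapping torus of $G$ is conjugate in $G$ into a member of $\mathcal P$, the pair $(G,\mathcal P)$ is relatively hyperbolic, and every finitely generated subgroup of $G$ is relatively quasi-convex. Every sub-mapping torus $P$ has the form $A\rtimes\langle s\rangle$ with $A=P\cap\F$ finitely generated.
\end{theorem}

\begin{lemma}\label{lem:intersection}
Let $G=\F\rtimes\langle t\rangle$ with $\F$ of finite rank, let $H\leqslant G$ be finitely generated and let $P=A\rtimes\langle s\rangle$ be a sub-mapping torus. Then $H\cap P$ is finitely generated, and $P$ has only finitely many finite orbits in $H\backslash G$.
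\end{lemma}

\begin{proof}
By M.~Hall's theorem, $A$ is a free factor of a finite index subgroup $\F'\leqslant\F$. Some $s^n$ with $n\geqslant1$ normalises $\F'$. Put $G'=\F'\rtimes\langle s^n\rangle$, $P'=A\rtimes\langle s^n\rangle$ and $H'=H\cap G'$. The double $G'*_{P'}G'=(\F'*_A\F')\rtimes\Z$ is free-by-cyclic, hence coherent. So its finitely generated subgroup $H'*_{H'\cap P'}H'$ is finitely presented. This forces $H'\cap P'$, and hence $H\cap P$, to be finitely generated.

Suppose that $Hg$ has a finite $P$-orbit. Then $gP_0g^{-1}\leqslant H$ for some $P_0$ of finite index in $P$. By Theorem~\ref{thm:Linton} applied to $H$, we may choose the representative $g$ so that $gP_0g^{-1}$ lies in one of finitely many sub-mapping tori $Q\leqslant H$. Multiplying by an element of $Q$, we may assume that $g=t^jf$ with $f\in\F$ and $j$ bounded. Then $fAf^{-1}$ meets the finitely generated group $(Q\cap\F)^{t^j}$ non-trivially. This leaves finitely many possibilities for the double coset $(Q\cap\F)^{t^j}fA$ \cite{St83}, and hence for $HgP$.
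\end{proof}

\begin{lemma}\label{lem:free}
Let $G$ be a hyperbolic mapping torus of a free group and let $K\leqslant G$ be finitely generated. If $sKs^{-1}\leqslant K$ and no positive power of $s$ lies in $K$, then $K$ is free.
\end{lemma}

\begin{proof}
The group $G$ is coherent of cohomological dimension at most two, so $K$ is hyperbolic \cite{Ge96}. Suppose that $K$ is not free. Conjugation by $s$ sends each one-ended Grushko factor of $K$ into a conjugate of such a factor. So some $g=ks^n$, with $k\in K$ and $n\geqslant1$, conjugates a one-ended factor $K_1$ into itself. One-ended torsion-free hyperbolic groups are co-Hopfian \cite{Se97}, so $K_1$ is normal of infinite index in $\langle K_1,g\rangle$. But a finitely presented normal subgroup of infinite index in a group of cohomological dimension two is free \cite{Bi76}.
\end{proof}

\subsection{Segments and flaring}\label{sec:flaring}

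From here until Section~\ref{sec:proofmain}, $\F$ has finite rank, $\psi$ is an automorphism and $G=M(\psi)$ is hyperbolic. Fix a basis of $\F$. Let $d$ be the word metric on $G$ given by this basis and $t$, and let $[x,y]_G$ denote a geodesic. By Brinkmann's theorem \cite{Br00}, after replacing $t$ by a power we have
\begin{equation}\label{eq:flare}
\max\{|\psi(f)|,|\psi^{-1}(f)|\}\geqslant8|f|\qquad\text{for all }f\in\F.
\end{equation}
We assume this throughout. All statements have a mirror image, obtained by exchanging $t$ and $t^{-1}$, which we use freely.

Each coset $g\F$ spans a tree with its own metric $d_\F$. Unless $d$ is mentioned, distances within a coset refer to $d_\F$. A \emph{segment} is an unoriented geodesic $[x,y]$ of positive length in one of these trees. Right multiplication by $t^{\pm1}$ acts between these trees as $\psi^{\pm1}$. So there are integers $\kappa\geqslant8$ and $B\geqslant1$ with the following properties: these maps are $\kappa$-Lipschitz, they send the median of three points to within $B$ of the median of their images, and they send the vertices of $[x,y]$ to a set at Hausdorff distance at most $B$ from $[xt^{\pm1},yt^{\pm1}]$. Put
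\[
D=7\kappa B,\qquad \ell=2\kappa(B+D),\qquad L_0=100\kappa B,\qquad L_1=2\kappa L_0 .
\]

For $\sigma=[x,y]$, write $|\sigma|$ for its length and $|\sigma|_\pm=d_\F(xt^{\pm1},yt^{\pm1})$. Call $\sigma$ \emph{forward} if $|\sigma|_+\geqslant8|\sigma|$ and \emph{backward} if $|\sigma|_-\geqslant8|\sigma|$. By \eqref{eq:flare}, at least one of these holds.

\begin{lemma}\label{lem:persist}
Let $\sigma=[x,y]$ be forward with $|\sigma|\geqslant2\kappa e$, and let the endpoints of $\sigma'$ lie within $e$ of $xt$ and $yt$ respectively. Then $\sigma'$ is forward and $2|\sigma|\leqslant|\sigma'|\leqslant2\kappa|\sigma|$.
\end{lemma}

\begin{proof}
We have $8|\sigma|-2e\leqslant|\sigma'|\leqslant\kappa|\sigma|+2e$. Also $|\sigma'|_-\leqslant|\sigma|+2\kappa e<8|\sigma'|$, so $\sigma'$ is not backward.
\end{proof}

Let $\sigma^\#$ be the intersection of the segments $[x't,y't]$ over all $[x',y']\supseteq\sigma$. It is obtained from $[xt,yt]$ by removing at most $B$ edges at each end. Let $\sigma^+$ be obtained from $\sigma^\#$ by removing $D$ further edges at each end; it may be empty. Define $\sigma^-$ likewise using $t^{-1}$, and write $\sigma^{(n)}$ and $\sigma^{(-n)}$ for the $n$-fold iterates. These operations commute with left multiplication and preserve inclusions, and $(\sigma^+)^-\subseteq\sigma$. By Lemma~\ref{lem:persist},
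\begin{equation}\label{eq:grow}
\sigma\text{ forward and }|\sigma|\geqslant\ell\quad\Longrightarrow\quad\sigma^{(n)}\text{ forward and }|\sigma^{(n)}|\geqslant2^n|\sigma|.
\end{equation}

\subsection{Arcs}

Let $Y$ be a non-empty subset of a coset of $\F$ and let $T(Y)$ be its convex hull. A \emph{node} of $T(Y)$ is a median of three, not necessarily distinct, points of $Y$. Equivalently, it is a point of $Y$ or a vertex of valence at least three. The nodes cut $T(Y)$ into segments, called \emph{arcs}. An arc is determined by the partition of $Y$ that it induces. An arc is \emph{long} if its length is at least $L_0$, and \emph{short} otherwise. A segment in $T(Y)$ is \emph{good} if all its edges lie in short arcs. Good segments stay good when $Y$ is enlarged. We use the same terms in the quotient of $T(Y)$ by a subgroup preserving $Y$, with reduced paths in place of segments.

\begin{lemma}\label{lem:arcs}
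Let $\alpha=[p,q]$ be a long arc of $T(Y)$ and let $\sigma\subseteq T(Y)$ be a segment.
\begin{enumerate}
\item There is an arc $\Psi\alpha$ of $T(Yt)$, with endpoints within $2B$ of $pt$ and $qt$, which partitions $Yt$ as $\alpha$ partitions $Y$. In particular $\Psi$ is injective, and its mirror image $\Psi^{-1}$ inverts it whenever both are defined.
\item We have $\sigma^+\subseteq T(Yt)$. If $\sigma\subseteq\alpha$, then $\sigma^+\subseteq\Psi\alpha$.
\item If $\sigma$ is good, then $\sigma^+$ shares no edge with an arc of $T(Yt)$ of length at least $L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $n$ is a node on the $p$-side of $\alpha$, then $p$ is the median of $n,p,q$. So $nt$ projects to $[pt,qt]$ within $B$ of $pt$, and similarly on the $q$-side. Every node of $T(Yt)$ is within $B$ of the image of a node, and so projects within $2B$ of $pt$ or $qt$. There are also nodes within $B$ of $pt$ and of $qt$. Hence the part of $[pt,qt]$ further than $2B$ from its ends lies in a single arc, which has the stated properties.

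(2) The first claim holds because $\sigma$ lies in a segment with endpoints in $Y$. The second holds because $D\geqslant2B$.

(3) Suppose that $\sigma^+$ shares an edge with such an arc $\beta$. As $\sigma^\#\subseteq T(Yt)$ extends $\sigma^+$ by $D$ on both sides, $\sigma^\#\cap\beta$ has length at least $D$. Multiplying its endpoints by $t^{-1}$ gives two points at least $7B$ apart, each within $B$ of $\sigma$ and within $3B$ of $\Psi^{-1}\beta$. So $\sigma$ shares an edge with $\Psi^{-1}\beta$, which has length at least $L_1/\kappa-4B\geqslant L_0$. This is a contradiction.
\end{proof}

\section{Almost invariant Stallings graphs}\label{sec:approx}

Until Section~\ref{sec:proofmain}, fix a finitely generated $H\leqslant G$ such that $N=H\cap\F$ is non-trivial and either $t\in H$ or $H\leqslant\F$. Put $\Omega=H\backslash G$ and
\[
\Delta=H\Big\backslash\bigsqcup_{k\in\Z}T(Nt^k).
\]
This is a subgraph of the Schreier graph of $\F$ acting on $\Omega$, and $\Psi$ acts injectively on its long arcs.

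For a finitely generated $X\leqslant N$, the finite graph $\Gamma(X,k)=X\backslash T(Xt^k)$ immerses in $\Delta$. It is the pointed Stallings graph \cite{St83} of $\psi^k(X)$, and it has at most $3\rk(X)$ arcs. Write $\Gamma(X)=\Gamma(X,0)$, and write $v(X)$ for its number of vertices. An \emph{approximation} $\Theta$ is a finite disjoint union of graphs $\Gamma(X,k)$, and $\Theta t$ is obtained by replacing each $k$ with $k+1$.

The first part of the next lemma records the effect of the exceptional folds of \cite{FH99}.

\begin{lemma}\label{lem:fold}
Let $X\leqslant Z\leqslant N$ be finitely generated, with $Z$ generated by $X$ and $r$ further elements. Let $I=\Gamma(X')$ be the image of $\Gamma(X)$ in $\Gamma(Z)$.
\begin{enumerate}
\item For some $q\leqslant r$, the group $X'$ is generated by $X$ and $q$ elements, and $Z$ is generated by $X'$ and $r-q$ elements.
\item At most $2r$ oriented edges outside $I$ begin in $I$, and at most $2r$ nodes of $\Gamma(Z)$ lie outside $I$.
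\item $v(\psi^{\pm1}X')\leqslant v(\psi^{\pm1}X)+C_0$, where $C_0$ depends only on $r$ and $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Wedge $r$ loops onto $\Gamma(X)$ and fold to obtain $\Gamma(Z)$. At each stage consider the image of $\Gamma(X)$, the subgroup of $\F$ that it carries, and the rank of the whole graph minus the rank of this image. This difference starts at $r$. If a fold identifies two vertices of the image but no two of its edges, then the subgroup gains one generator and the difference drops by one. Any other fold leaves the subgroup unchanged and does not increase the difference.

(2) The graph $\Gamma(Z)/I$ has rank at most $r$, and its vertices other than $I$ have valence at least two. Now count valences.

(3) We have $T(X')=X'\cdot T(X)$. So every vertex of $\Gamma(\psi X')$ lies within $2B$ of the image of $\Gamma(\psi X)$. By (2) applied to $\psi X\leqslant\psi X'$, at most $2r$ edges leave this image. So boundedly many vertices lie outside it. The same argument applies to $\psi^{-1}$.
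\end{proof}

\begin{proposition}\label{prop:approx}
There are a constant $C$ and approximations $\Theta_1,\Theta_2,\dots$ with the following properties.
\begin{enumerate}
\item The set of images in $\Delta$ of good paths of $\Theta_m$ increases with $m$, and the union of these sets consists of all good paths of $\Delta$. Each arc of $\Delta$ is the image of an arc of $\Theta_m$ for all large $m$.
\item After discarding at most $C$ arcs from each of $\Theta_m$ and $\Theta_mt$, the unions of the remaining arcs are isomorphic, by an isomorphism which takes arcs to arcs and commutes with the maps to $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $H\leqslant\F$, take $\Theta_m=\bigsqcup_{|k|\leqslant m}\Gamma(H,k)$.

Suppose that $t\in H$, so that $\Gamma(X,1)\cong\Gamma(\psi X)$ over $\Delta$. Write $H=\langle S,t\rangle$ with $S\subset N$ of finite size $r$. Call a finitely generated $X\leqslant N$ \emph{admissible} if $Z=\langle X,\psi X\rangle$ is generated by $X$ and $r$ elements, and also by $\psi X$ and $r$ elements. The subgroups $S_m=\langle\psi^j(S)\mid |j|\leqslant m\rangle$ are admissible and exhaust $N$. Put $X_0=1$. Among the admissible subgroups containing $X_{m-1}$ and $S_m$, let $X_m$ minimise $v(X)+v(\psi X)$. Put $\Theta_m=\Gamma(X_m)$. Property (1) holds because the $X_m$ increase to $N$.

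Write $X=X_m$ and $Z=\langle X,\psi X\rangle$, and let $X'=\langle X,\delta_1,\dots,\delta_q\rangle$ be as in Lemma~\ref{lem:fold}. Then
\[
\langle X',\psi X'\rangle=\langle Z,\psi(\delta_1),\dots,\psi(\delta_q)\rangle .
\]
This group is generated by $X'$ and $(r-q)+q$ elements. It is also generated by $\psi X'$ and the $r$ elements which generate $Z$ over $\psi X$. So $X'$ is admissible. Minimality and Lemma~\ref{lem:fold}(3) give $v(X)-v(X')\leqslant C_0$. Hence at most $2C_0$ vertices of $\Gamma(X)$ share their image in $\Gamma(Z)$ with another vertex. The mirror argument gives the same bound for $\Gamma(\psi X)\to\Gamma(Z)$.

Call a vertex of $\Gamma(Z)$ \emph{bad} if it is the base point or if, for one of these two maps, it has several preimages, or is a node outside the image, or lies in the image and meets an edge outside it. By Lemma~\ref{lem:fold}(2), the number of bad vertices and of their preimages is bounded independently of $m$. Each map is injective and preserves valences at the vertices lying over vertices which are not bad, and its image contains all nodes which are not bad. So the union of the arcs of $\Gamma(Z)$ containing no bad vertex lifts isomorphically to both graphs. Every other arc of either graph contains a preimage of a bad vertex. This proves (2).
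\end{proof}

The following consequence plays the role of Ahlfors' finiteness theorem.

\begin{corollary}\label{cor:Ahlfors}
For every $L\geqslant L_0$, each of $\Theta_m$, $\Theta_mt$ and $\Delta$ has at most $3C$ arcs with length in $[L,2L)$.
\end{corollary}

\begin{proof}
Let $n(\Theta,L)$ count the forward arcs of $\Theta$ of length at least $L$. Lemmas~\ref{lem:persist} and~\ref{lem:arcs}(1) and Proposition~\ref{prop:approx}(2) give
\[
n(\Theta_m,L)\leqslant n(\Theta_mt,2L)\leqslant n(\Theta_m,2L)+C.
\]
So $\Theta_m$ has at most $C$ forward arcs with length in $[L,2L)$, and $\Theta_mt$ has at most $2C$. For backward arcs the roles of the two graphs are exchanged. The bound for $\Delta$ follows from Proposition~\ref{prop:approx}(1).
\end{proof}

\section{Good paths and sub-mapping tori}\label{sec:good}

A segment $\sigma$ and a point $\omega\in\Omega$ determine a path $\omega\sigma$ in the Schreier graph. Let $U_m(\sigma)$ be the finite set of those $\omega$ for which $\omega\sigma$ is the image of a good path of $\Theta_m$. These sets increase to the set $U(\sigma)$ of those $\omega$ for which $\omega\sigma$ is a good path of $\Delta$. Note that $U_m(g\sigma)=U_m(\sigma)g^{-1}$. Write
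\[
\sigma\succeq\sigma'\quad\text{if}\quad\sup_m|U_m(\sigma)-U_m(\sigma')|<\infty.
\]
This relation is transitive and invariant under left multiplication, and it holds if $\sigma'\subseteq\sigma$. Since $U_m(\sigma)$ and $U_m(g\sigma)$ have the same finite size, the set $\{g\in G\mid\sigma\succeq g\sigma\}$ is a subgroup.

\begin{lemma}\label{lem:flow}
We have $\sigma\succeq\sigma^+$ and $\sigma\succeq\sigma^-$ whenever these are segments.
\end{lemma}

\begin{proof}
Let $\omega\in U_m(\sigma)$. By Lemma~\ref{lem:arcs}, the path $\omega\sigma^+$ is the image of a path $\gamma$ in $\Theta_mt$ which uses no arc of length at least $L_1$. Suppose that $\gamma$ uses no arc with length in $[L_0,L_1)$ and no discarded short arc. Then Proposition~\ref{prop:approx}(2) carries it to a good path of $\Theta_m$, so $\omega\in U_m(\sigma^+)$. By Corollary~\ref{cor:Ahlfors}, the arcs just excluded have boundedly many edges in total. So there are boundedly many exceptional paths $\gamma$, and hence boundedly many exceptional $\omega$. For $\sigma^-$, first pass from $\Theta_m$ to $\Theta_mt$ by Proposition~\ref{prop:approx}(2), and then apply the mirror image of Lemma~\ref{lem:arcs}.
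\end{proof}

\begin{proposition}\label{prop:recurrence}
For each segment $\sigma$ of length $\ell$ there are a segment $w$ and a sub-mapping torus $P\leqslant G$ such that $\sigma\succeq w$ and $w\succeq gw$ for all $g\in P$.
\end{proposition}

\begin{proof}
By symmetry we may assume that $\sigma$ is forward. Let $\mathcal W$ be the set of forward segments of length $\ell$; it has finitely many $G$-orbits. If $u\in\mathcal W$ and $n\geqslant1$, then every subsegment $\rho\subseteq u^{(n)}$ of length $\ell$ lies in $\mathcal W$. Otherwise $\rho$ is backward, and $\rho^{(-n)}\subseteq u$ has length at least $2^n\ell$ by \eqref{eq:grow}.

Say that $v$ \emph{occurs} in a segment if a $G$-translate of $v$ is contained in it. Call $(w,n)$ \emph{periodic} if $w\in\mathcal W$, $n\geqslant1$ and $w$ occurs in $w^{(n)}$. By the pigeonhole principle, for any $u\in\mathcal W$ and $n\geqslant1$ there is a periodic pair $(w',n')$ with $n\mid n'$ and $w'\subseteq u^{(nj)}$ for some $j$. Let $\mathcal S(w,n)$ be the set of members of $\mathcal W$ which occur in some $w^{(nj)}$. Among the periodic pairs with $w$ contained in a forward iterate of $\sigma$, choose one with $\mathcal S(w,n)$ minimal. Then $\sigma\succeq w$ by Lemma~\ref{lem:flow}.

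Let $v\in\mathcal S(w,n)$ and let $(w',n')$ be obtained from $v$ and $n$ as above. Then $\mathcal S(w',n')\subseteq\mathcal S(w,n)$, so equality holds. Hence $w$ occurs in $v^{(nj)}$ for some $j$, and then for all larger $j$. So there is one integer $j_0$ such that $w$ occurs in $v^{(nj_0)}$ for every $v\in\mathcal S(w,n)$.

The conclusion required of $w$ is invariant under translation, up to conjugating $P$. So assume that $w\subseteq\F$, and choose $s\in t^n\F$ with $sw\subseteq w^{(n)}$. For segments $\rho\subseteq\F$ put $\Phi(\rho)=s^{-1}\rho^{(n)}$, so that $\Phi(f\rho)=f^s\Phi(\rho)$ for $f\in\F$. The segments $w\subseteq\Phi(w)\subseteq\Phi^2(w)\subseteq\cdots$ exhaust a ray or line $\lambda\subseteq\F$. Let
\[
\Sigma=\{f\in\F\mid fw\subseteq\lambda\},\qquad A=\langle\Sigma\rangle.
\]
Then $1\in\Sigma$ and $\Sigma^s\subseteq\Sigma$. Every vertex of $\Phi^{j+j_0}(w)$ lies within a uniformly bounded distance of $\Phi^{j_0}(v)$ for some subsegment $v\subseteq\Phi^j(w)$ of length $\ell$, and $\Phi^{j_0}(v)$ contains a translate of $w$. So $\Sigma$ is at finite Hausdorff distance from $\lambda$. Thus $A$ is infinite and is generated by elements $f^{-1}f'$ of bounded length, with $f,f'\in\Sigma$. Since $A^s\leqslant A$, the group $P=\langle A,s\rangle$ is a sub-mapping torus.

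Finally, $w\succeq w^{(n)}\succeq sw$. If $f\in\Sigma$, then $w\succeq w^{(nj)}=s^j\Phi^j(w)\succeq s^jfw$ for large $j$. So the subgroup $\{g\mid w\succeq gw\}$ contains $P$.
\end{proof}

\section{Narrow ends}\label{sec:narrow}

\begin{proposition}\label{prop:narrow}
Let $P\leqslant G$ be a sub-mapping torus and let $J\leqslant P$ be finitely generated of infinite index. Let $V_1\subseteq V_2\subseteq\cdots$ be finite subsets of $J\backslash P$ with union $V$, such that $\sup_m|V_mg-V_m|<\infty$ for each $g\in P$.
\begin{enumerate}
\item There are finitely many degenerate pairs $(K_i,s_i)$ for $J$ in $P$ such that $V$ lies within bounded distance of $\{J\}\cup\bigcup_i\{Js_i^k\mid k\geqslant0\}$.
\item For each $R$ there is a constant $c$ with the following property. If a word of length $n$ in the generators of $P$ traces a loop at $J$ in the $R$-neighbourhood of $V\cup\{J\}$, then it represents an element of length at most $c^n$ in $J$.
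\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi$ be a finite simplicial 2-complex with $\pi_1\Xi=P$, and let $\Xi_J$ be the cover corresponding to $J$. Identify $J\backslash P$ with the set of lifts of a maximal tree of $\Xi$, and so regard $V_m$ and $V$ as sets of vertices. There is a constant $C_1$ such that each coboundary $\delta V_m$ has at most $C_1$ edges. The same then holds for $\delta V$.

Choose a finite connected subcomplex $Y\subseteq\Xi_J$ which contains the base point and $\delta V$ and carries $\pi_1\Xi_J$. Each component of $\Xi_J-Y$ has all or none of its vertices in $V$. Each unbounded component of the first kind meets $\delta V_m$ for large $m$, so their number is bounded independently of $Y$. Enlarge $Y$ so that this number is maximal. Then each of them is one-ended, and together they contain all but finitely many points of $V$. Fix one of them, $E$, and a proper edge ray $\rho$ in $E$.

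Join the midpoints of the edges of $\delta V_m$ across the triangles of $\Xi_J$. The components of the resulting graph are two-sided tracks, in the sense of Dunwoody \cite{Du85}, with at most $C_1$ vertices. For large $m$ the ray $\rho$ begins in $V_m$, and it eventually leaves $V_m$ for good. So it crosses one of these tracks, $\tau_m$, an odd number of times. As $V_m$ contains longer and longer initial parts of $\rho$, the tracks $\tau_m$ leave every compact set. For large $m$ the track $\tau_m$ misses $Y$, so it separates $\Xi_J$. The side $W_m$ not containing $Y$ contains the tail of $\rho$. Since $E$ is one-ended, $W_m$ contains all of $E$ outside a compact set.

The co-oriented tracks $\tau_m$ fall into finitely many isomorphism types over $\Xi$. Choose $\tau_m$ and $\tau_{m'}$ of the same type with $\overline{W}_{m'}\subset W_m$. The region $\mathcal R=\overline{W}_m-W_{m'}$ is compact and connected. Gluing its two boundary tracks to each other gives a finite cover $\Xi'$ of $\Xi$.

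Join the base point to $\tau_m$ by a path, and let $K\leqslant J$ be the image of $\pi_1\tau_m$. The group $J$ is the amalgam over $K$ of the images of the fundamental groups of the two sides. The side containing $Y$ has image $J$, so $\pi_1\overline{W}_m$ and $\pi_1\mathcal R$ have image $K$. Let $s\in P$ be represented by a path in $\mathcal R$ from the base point of $\tau_m$ to the corresponding point of $\tau_{m'}$. Then $sKs^{-1}\leqslant K$, and $\pi_1\Xi'=\langle K,s\rangle$ has finite index in $P$. So $K\neq1$, and each $\langle K,s^n\rangle$ with $n\geqslant1$ has finite index in $P$. Hence $s^n\notin J$. By Lemma~\ref{lem:free}, $(K,s)$ is a degenerate pair for $J$.

The infinite cyclic cover of $\Xi'$ dual to the track is a chain of copies $\mathcal R_i$ of $\mathcal R$. The fundamental group of $\mathcal R_+=\bigcup_{i\geqslant0}\mathcal R_i$ has image $K\leqslant J$. So the inclusion of $\mathcal R_0=\mathcal R$ extends to a map $\mathcal R_+\to\Xi_J$ over $\Xi$. A path in $\overline{W}_m$ starting on $\tau_m$ lifts to $\mathcal R_+$, since its lift to the chain could leave $\mathcal R_+$ only where the path crosses $\tau_m$. Thus $W_m$ lies in the image of $\mathcal R_+$, which is within bounded distance of $\{Js^k\mid k\geqslant0\}$. This proves (1).

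For (2), the $R$-neighbourhood of $V\cup\{J\}$ differs from $V$ by a finite set, as $\delta V$ is finite. So the loop consists of edges in a fixed finite subcomplex and $O(n)$ excursions of length $O(n)$ into the regions $W_m$, one region for each $E$. Close up an excursion inside $\tau_m$. The resulting loop lifts to a loop in the first $O(n)$ blocks of $\mathcal R_+$. So it is a product of $O(n)$ elements $s^iks^{-i}$, with $0\leqslant i\leqslant O(n)$ and $k$ in a fixed finite subset of $K$. Each of these has at most exponential length in $K$.
\end{proof}

A \emph{cluster} is a component of the graph obtained from $\Delta$ by deleting the interiors of the long arcs. The long arcs attached to it are its \emph{legs}. A cluster is \emph{large} if it contains a reduced path of length $\ell$. Otherwise it is \emph{small}, and is then a tree of diameter less than $\ell$. Let $\mathcal U\subseteq\Omega$ be the set of vertices of large clusters. We measure distances in $\Omega$ in the Schreier graph of $G$.

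\begin{corollary}\label{cor:clusters}
The set $\mathcal U$ lies within bounded distance of a finite union of sets $U(w)$, with $w$ as in Proposition~\ref{prop:recurrence}, together with the point $H$. It also lies within bounded distance of $\{H\}\cup\bigcup_i\{Hs_i^k\mid k\geqslant0\}$ for finitely many degenerate pairs $(K_i,s_i)$ for $H$.
\end{corollary}

\begin{proof}
Every point of $\mathcal U$ is within bounded distance of $U(\sigma)$ for one of the finitely many segments $\sigma$ of length $\ell$ with an endpoint at $1$. If $w$ and $P$ are given by Proposition~\ref{prop:recurrence}, then $U(\sigma)-U(w)$ is finite. This proves the first claim.

The sets $U_m(w)$ have uniformly bounded coboundary in the Schreier graph of $P$ acting on $\Omega$. Each infinite $P$-orbit which meets $U(w)$ contributes to this coboundary for large $m$, so there are finitely many such orbits. By Lemma~\ref{lem:intersection}, there are finitely many finite orbits, and each infinite orbit $HgP$ is a copy of $J\backslash P$ with $J=P\cap H^g$ finitely generated. Apply Proposition~\ref{prop:narrow} in each infinite orbit meeting $U(w)$. If $(K,s)$ is degenerate for $J$, then $(gKg^{-1},gsg^{-1})$ is degenerate for $H$, and $Hgs^k$ is within bounded distance of $H(gsg^{-1})^k$.
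\end{proof}

\section{The convex hull}\label{sec:hull}

\subsection{Flaring away from the large clusters}

A \emph{forward tail} is a maximal sequence $\alpha_0,\alpha_1,\dots$ of long forward arcs of $\Delta$ with $\alpha_{k+1}=\Psi\alpha_k$. Lengths along it grow by factors between $2$ and $2\kappa$, by Lemma~\ref{lem:persist}. So each long forward arc lies in a unique forward tail, and each tail has a member with length in $[L,2\kappa L)$ for all large $L$. By Corollary~\ref{cor:Ahlfors}, there are finitely many forward tails. The same holds for \emph{backward tails}, defined using $\Psi^{-1}$, and every long arc lies in a tail.

\begin{lemma}\label{lem:late}
In a forward tail $(\alpha_k)$, for all large $k$, every subpath $\rho$ of $\alpha_k$ satisfies $|\rho|_-\leqslant|\rho|/4+10\kappa\ell$.
\end{lemma}

\begin{proof}
Suppose that this fails for $\rho$, so that $|\rho|\geqslant10\ell$ and $|\rho|_->|\rho|/4$. Then $|\rho^-|\geqslant|\rho|/4-\ell\geqslant\ell$ and $|\rho^-|_+\leqslant|\rho|+\ell<8|\rho^-|$. So $\rho^-$ is backward, and $\rho^{(-k)}$ has length at least $2^{k-1}\ell$ by \eqref{eq:grow}. But it lies in $\alpha_0$ by Lemma~\ref{lem:arcs}(2). This bounds $k$.
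\end{proof}

\begin{lemma}\label{lem:mixed}
Only finitely many small clusters have both a leg in a forward tail and a leg in a backward tail.
\end{lemma}

\begin{proof}
We work with lifts to the trees $T(Y)$, where $Y=Nt^k$. The \emph{size} of a cluster $Q\subseteq T(Y)$ is its number of legs plus $|Q\cap Y|$. Small clusters have size at most some $n_0$. Each node in the interior of a segment of $Q$ accounts for a different leg or point of $Q\cap Y$. So a cluster of size at most $n_0$ has diameter at most $d_0=(n_0+1)L_0$. Put $d_1=\kappa d_0+4B$. Let $\mathcal E$ be the finite set consisting of the long arcs of $\Delta$ of length at most $\max\{L_1,d_1\}$ and the first arcs of the backward tails.

Let $Q$ be a cluster of size at most $n_0$ with a leg $\alpha$ in a forward tail, and suppose that no $\Psi^j\alpha$ with $j\geqslant0$ comes within $d_1$ of $\mathcal E$ in $\Delta$. The latter holds for all but finitely many $\alpha$. Then no leg of $Q$ lies in $\mathcal E$, so $\Psi$ sends all the legs to long arcs. By Lemma~\ref{lem:arcs}(1), these arcs cut out a subtree $Q'$ of $T(Yt)$ which contains exactly the points $(Q\cap Y)t$ of $Yt$ and has diameter at most $d_1$. A long arc inside $Q'$ would lie in $\mathcal E$ and be within $d_1$ of $\Psi\alpha$. So $Q'$ is a cluster of the same size as $Q$, and the argument can be repeated with $Q'$ and $\Psi\alpha$.

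Hence no $\Psi$-iterate of a leg of $Q$ lies in $\mathcal E$. In particular, no leg of $Q$ lies in a backward tail.
\end{proof}

Put $L_2=100\kappa\ell$.

\begin{proposition}\label{prop:contract}
Fix $L\geqslant L_2$. All but finitely many of the reduced paths $\gamma$ of length $L$ in $\Delta$ which miss $\mathcal U$ satisfy $\min\{|\gamma|_+,|\gamma|_-\}\leqslant|\gamma|/2$.
\end{proposition}

\begin{proof}
Discard the finitely many paths which meet a long arc of length at most $L$, or an arc too early in its tail for Lemma~\ref{lem:late} or its mirror image, or a cluster as in Lemma~\ref{lem:mixed}. Any other path is a concatenation $\rho_1c\rho_2$, with some factors possibly trivial, where $c$ lies in a small cluster and the $\rho_i$ lie in tails of the same kind. If these are forward tails, then $|\gamma|_-\leqslant|\gamma|/4+21\kappa\ell\leqslant|\gamma|/2$. The other case is symmetric.
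\end{proof}

We use Mitra's theorem on Cannon--Thurston maps \cite{Mi98} in the following form. For each $e$ there is $R(e)$ such that, whenever $x,p,q$ lie in one coset of $\F$,
\begin{equation}\label{eq:Mitra}
d(x,[p,q]_G)\leqslant e\quad\Longrightarrow\quad d_\F(x,[p,q])\leqslant R(e).
\end{equation}

\begin{proposition}\label{prop:hull}
The geodesics of $G$ with endpoints in $H$ project to a bounded neighbourhood of $\mathcal U\cup\{H\}$ in $\Omega$.
\end{proposition}

\begin{proof}
Let triangles in $G$ be $\delta$-slim. If $t\in H$, then $H=N\langle t\rangle$ and $\langle t\rangle$ is a geodesic. So it suffices to consider geodesics $[1,h]_G$ with $h\in N$. Put $e=R(4\delta)+4\delta$, and fix a large integer $R$, to be specified in terms of $G$ alone. Suppose that $y\in[1,h]_G$ and that $Hy$ is very far from $\mathcal U\cup\{H\}$, compared with $R$. Let $y\in\F t^k$.

Fix $1\neq c\in N$, and put $p=c^Mt^k$ and $q=hc^Mt^k$ with $M$ large. Consider the hexagon with vertices $1,c^M,p,q,hc^M,h$. The sides $[1,c^M]_G$ and $[hc^M,h]_G$ are uniformly close to $H$. The two sides of length $|k|$ are far from $y$ when $M$ is large. So $d(y,[p,q]_G)\leqslant4\delta$. By \eqref{eq:Mitra}, there is a vertex $x\in[p,q]\subseteq T(Nt^k)$ within $R(4\delta)$ of $y$, and $d(x,[p,q]_G)\leqslant e$.

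Let $\sigma_0=[a_0,b_0]\subseteq[p,q]$ be the segment of length $2R$ centred at $x$, with $a_0$ on the side of $p$. As $Hy$ is far out, the conclusion of Proposition~\ref{prop:contract} holds for all paths of $\Delta$ near $Hx$ with length in $[L_2,2R]$. By symmetry, assume that $|\sigma_0|_-\leqslant|\sigma_0|/2$. Put $\sigma_i=\sigma_0^{(-i)}=[a_i,b_i]$; these segments project to $\Delta$ by Lemma~\ref{lem:arcs}(2). If $|\sigma_i|\geqslant L_2$ and $|\sigma_i|_-\leqslant|\sigma_i|/2$, then
\[
|\sigma_i|/2\kappa\leqslant|\sigma_{i+1}|\leqslant|\sigma_i|/2,\qquad|\sigma_{i+1}|_+\geqslant|\sigma_i|-\ell>|\sigma_{i+1}|/2 .
\]
So either $|\sigma_{i+1}|<L_2$ or, by Proposition~\ref{prop:contract}, $|\sigma_{i+1}|_-\leqslant|\sigma_{i+1}|/2$. Thus there is a first $j$ with $|\sigma_j|<L_2$, and $\log_{2\kappa}(2R/L_2)\leqslant j\leqslant\log_2(2R)$.

Now consider the hexagon with vertices $p,a_0,a_j,b_j,b_0,q$. We claim that the distance in $G$ from $x$ to each side other than $[p,q]_G$ tends to infinity with $R$, uniformly. For $[p,a_0]_G$ and $[b_0,q]_G$ this is \eqref{eq:Mitra}. The side $[a_j,b_j]_G$ has length less than $L_2$, and $d(x,a_j)\geqslant j$. The sequence $(a_i)$ has steps of length at most $B+D+1$, each lowering the exponent sum of $t$ by one. So it is a uniform quasi-geodesic, and
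\[
d(x,a_i)\geqslant\max\{i,\ d(x,a_0)-(B+D+1)i\}\geqslant d(x,a_0)/(B+D+2).
\]
The Morse lemma gives the claim for $[a_0,a_j]_G$, and likewise for $[b_j,b_0]_G$. For large $R$ this contradicts $d(x,[p,q]_G)\leqslant e$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sec:proofmain}

For the first statement, we may replace $G$ by a finite index subgroup $G'$ and $H$ by $H\cap G'$. So let $G=\F\rtimes\langle t\rangle$.

Suppose first that $\F$ has finite rank. If $H\cap\F=1$, then $H$ is cyclic and quasi-convex. Otherwise, passing to a further finite index subgroup $\F\rtimes\langle s\rangle$, we may assume that \eqref{eq:flare} holds and that $t\in H$ or $H\leqslant\F$. The statement follows from Corollary~\ref{cor:clusters} and Proposition~\ref{prop:hull}.

Now let $\F$ have infinite rank. Free groups are locally quasi-convex, so we may assume that Theorem~\ref{thm:Linton} applies to $G$. The groups $P\in\mathcal P$ are quasi-convex, hyperbolic and \{fg free\}-by-cyclic. The intersections $H\cap gPg^{-1}$ are finitely generated, by \cite[Theorem 9.1]{Hr10} and \cite[Proposition 2.29]{Os06}. Let $\gamma$ be a geodesic with endpoints in $H$, and let $v_0,\dots,v_n$ be the vertices of a relative geodesic with the same endpoints. The $v_i$ are uniformly close to $H$ by relative quasi-convexity, and to $\gamma$ by \cite[Lemma 8.8]{Hr10}. So $\gamma$ is uniformly close to the union of the geodesics $[v_i,v_{i+1}]_G$. Either $v_i$ and $v_{i+1}$ are adjacent or, after translating by $H$, they lie in one of finitely many cosets $gP$. In the second case they are uniformly close to $H\cap gPg^{-1}$ \cite[Proposition 9.4]{Hr10}. It remains to apply the finite rank case to these finitely many subgroups $H\cap gPg^{-1}\leqslant gPg^{-1}$.

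The first statement shows that (3) implies (1). That (1) implies (2) is the theorem of Gitik--Mitra--Rips--Sageev \cite{GMRS98}. If $(K,s)$ is a degenerate pair, then the cosets $s^{-k}H$ with $k\geqslant0$ are distinct and $K\leqslant s^{-k}Hs^k$ for all of them. So (2) implies (3).\qed

\section{Fully irreducible monodromy}\label{sec:irreducible}

\subsection{Proof of Corollary~\ref{cor:irreducible}}

The hyperbolic mapping torus of an irreducible monomorphism is cocompactly cubulated, by Hagen--Wise \cite{HW16}. So $G$ is virtually compact special, by Agol \cite{Ag13}. Its first $L^2$-Betti number vanishes \cite{Lu94}. By Kielak's theorem \cite{Ki20}, a finite index subgroup maps onto $\Z$ with finitely generated kernel, and this kernel is free by Lemma~\ref{lem:free}. So Theorem~\ref{main} applies. Moreover, every sub-mapping torus of $G$ has finite index, by Mutanguha \cite{Mu20,Mu21}.

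Thus a degenerate pair for $H$ gives a fibre or semi-fibre $K\leqslant H$ of a finite index subgroup $G'=\langle K,s\rangle$, and $H$ has infinite index. Conversely, suppose that $H$ has infinite index and contains such a $K$. Each $\langle K,s^n\rangle$ with $n\geqslant 1$ has finite index, so $(K,s)$ is degenerate. If $K$ is a fibre, then $H\cap G'=K$. This proves the dichotomy.

To bound the distortion, we may assume that $H$ has infinite index and that we are in the setting of Section~\ref{sec:approx}. For each of the finitely many $w$ in Corollary~\ref{cor:clusters}, let $E_w$ be a finite set of representatives for the right cosets in $G$ of the associated sub-mapping torus. The sets $V_m=\bigcup_wU_m(w)E_w$ satisfy the hypothesis of Proposition~\ref{prop:narrow} with $P=G$ and $J=H$. By Proposition~\ref{prop:hull}, part (2) of that proposition applies to all geodesic words representing elements of $H$. So the distortion is at most exponential. As $G$ has solvable word problem, membership in $H$ is decidable.

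A semi-fibre is conjugate to a proper subgroup of itself, so it is not separable. Quasi-convex subgroups of $G$ are separable \cite{HW08}. So are fibres of finite index subgroups, and hence so are their finite extensions. The last statement follows.\qed

\subsection{Proof of Proposition~\ref{prop:counterexample}}

As $G$ is hyperbolic, $\F$ has rank at least two. So $X=\psi(\F)$ has infinite index in $\F$. By M.~Hall's theorem there is $b\in\F$ with $\langle X,X^b\rangle=X*X^b$. Put $s=tb$ and $H=\langle X,s\rangle$. Then $\F^s=X^b$, so
\[
\F\geqslant X*\F^s\geqslant X*X^s*\F^{s^2}\geqslant\cdots.
\]
Hence the groups $X^{s^i}$ with $i\geqslant0$ generate their free product, and $H=X*\langle s\rangle$ is free. The group $G$ is not virtually free, since $\F$ has infinite height in it. So $H$ has infinite index. It contains the semi-fibre $X=\F^t$, and so it is not quasi-convex.

Suppose that $H$ is commensurable with a fibre or semi-fibre of a finite index subgroup. Then there are a finite index normal subgroup $G'$ and a non-zero homomorphism $\phi\colon G'\to\Z$ vanishing on $H\cap G'$. Choose $n\geqslant1$ with $t^n,s^n\in G'$, and let $\xi\colon G\to\Z$ be the exponent sum of $t$. Then $\phi$ vanishes on $\bigcup_jt^{nj}(X\cap G')t^{-nj}=\ker(\xi)\cap G'$ and on $s^n$. These generate a finite index subgroup, so $\phi=0$, a contradiction.\qed

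\section{The membership problem}\label{sec:membership}

\subsection{A permutation with a non-recursive orbit}

We use Conway's encoding of register machines \cite{Co72,Co87}, applied to a machine with non-recursive halting set which empties its registers before halting. It gives positive non-integral rationals $f_1,\dots,f_d$ with the following property. Let $g(n)=f_in$ for the least $i$ such that this is an integer, and let $g(n)=n$ if there is no such $i$. Then
\[
S=\{n\geqslant1\mid g^k(n)=1\text{ for some }k\geqslant0\}
\]
is not recursive. Note that $g(1)=1$.

To obtain a permutation we walk around a tree, a device familiar from reversible computation \cite{LMT00}.

\begin{lemma}\label{lem:permutation}
There are positive integers $p,q_1,\dots,q_p$ and a permutation $\theta$ of $\Z$ such that:
\begin{enumerate}
\item $\theta(r+pk)=\theta(r)+q_rk$ for $1\leqslant r\leqslant p$ and $k\in\Z$.
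\item The orbit of each positive integer is an infinite set of positive integers.
\item The orbit of $2$ is not recursive.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $\pi$ dividing no numerator or denominator of the $f_i$, and put $h(n)=\pi g(n)$. Then $h^k(n)=\pi^kg^k(n)$. Form a graph on the positive integers by making $n$ a child of $h(n)$. Each vertex has at most $d+1$ children, and $h$ raises the $\pi$-adic valuation by one. So the components are infinite trees in which every vertex has finitely many descendants. An integer $n$ lies in $S$ if and only if $\pi\nmid n$ and $n$ lies in the component of $1$. So this component is not recursive.

For $n\geqslant1$ define
\begin{align*}
\theta(2n-1)&=\begin{cases}2n'-1&\text{if $n'$ is the least child of $n$},\\2n&\text{if $n$ has no children},\end{cases}\\
\theta(2n)&=\begin{cases}2n'-1&\text{if $n'$ is the next child of $h(n)$ after $n$},\\2h(n)&\text{if $n$ is the greatest child of $h(n)$}.\end{cases}
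\end{align*}
This is a permutation of the positive integers. By induction on the number of descendants of $n$, the orbit of $2n-1$ passes through $2n'-1$ and $2n'$ for every descendant $n'$ of $n$, and then reaches $2n$. So the orbits are the sets $\{2n-1,2n\mid n\in T\}$, where $T$ is a component. This gives (2) and (3).

The possible children of $n$ are $n/\pi$ and the $n/(\pi f_i)$. Which of them are children depends only on the residue of $n$ modulo a fixed integer, and their order does not depend on $n$. So (1) holds for $k\geqslant0$, for suitable $p$ and $q_r$, and we use it to extend $\theta$ to $\Z$. The residue classes $\theta(r)+q_r\Z$ partition the large positive integers, so they partition $\Z$. Hence $\theta$ is a permutation.
\end{proof}

\subsection{An undecidable double coset}

Let $u,v$ be as in Theorem~\ref{thm:membership}, and let $m$ be their common length. Put
\[
P=\langle a,b\mid u=v\rangle,\qquad Q=\langle P,t\mid a^t=b\rangle,\qquad G=\langle Q,z\mid a^z=t\rangle .
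\]
Eliminating $t$ and $b$ shows that $G=G_{u,v}$. When $u=ab$ and $v=ba$, the group $Q$ is that of Burns--Karrass--Solitar \cite{BKS87}.

For positive integers $\mu,\nu$, let $K_{\mu,\nu}$ be the kernel of the map $P\to\Z$ given by $a\mapsto\mu$, $b\mapsto\nu$. Write $K=K_{1,1}$ and $c_i=a^i(ba^{-1})a^{-i}$. Rewritten in the $c_i$, the relation $u=v$ involves only $c_0,\dots,c_{m-1}$, and it involves each of $c_0$ and $c_{m-1}$ exactly once. So $K$ is free of rank $m-1$, and $P=K\rtimes\langle a\rangle$. For any positive $\mu,\nu$, the values of the map along the cyclic word $uv^{-1}$ attain their maximum and their minimum exactly once. So $K_{\mu,\nu}$ is finitely generated, by Brown's criterion \cite{Br87}. It is free by coherence and Bieri's theorem \cite{Bi76}.

\begin{proposition}\label{prop:doublecoset}
There are a finitely generated free subgroup $J\leqslant Q$, a recursive set $E$ of positive integers and a computable family $(g_n)_{n\in E}$ in $Q$ such that $\{n\in E\mid g_n\in J\langle t\rangle\}$ is not recursive. Moreover, $J$ meets $\langle t\rangle$ and each $g_n\langle t\rangle g_n^{-1}$ trivially.
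\end{proposition}

\begin{proof}
Take $\theta$ from Lemma~\ref{lem:permutation}, and let $q$ be a common multiple of the $q_r$. We define a right action of $Q$ on $\{0,\dots,p\}\times\Z$. For $1\leqslant r\leqslant p$ put
\begin{align*}
(0,k)a&=(0,k+p),&(0,k)b&=(0,k+q),&(0,r+pk)t&=(r,k),\\
(r,k)a&=(r,k+q/q_r),&(r,k)b&=(r,k+1),&(r,k)t&=(0,\theta(r)+q_rk).
\end{align*}
The permutations $a$ and $b$ commute, so they satisfy $u=v$. The map $t$ is a permutation, and the formulae give $at=tb$. So this is an action, and $(0,n)t^2=(0,\theta(n))$.

Let $J$ be the stabiliser of $(0,2)$. The quotient by $J$ of the Bass--Serre tree of $Q$ has a vertex for each $P$-orbit and an edge for each $\langle a\rangle$-orbit in $(0,2)Q$, so it is finite. The edge groups are trivial, and each vertex group is conjugate to some $K_{\mu,\nu}$. So $J$ is finitely generated and free.

Let $E$ be the set of $n\geqslant1$ with $(0,n)\in(0,2)Q$. It consists of the positive members of some residue classes modulo $p$. Fix, for each of these classes, one element of $Q$ sending $(0,2)$ into it. Multiplying by powers of $a$, we can compute elements $g_n$ with $(0,2)g_n=(0,n)$ for all $n\in E$. Now $g_n\in J\langle t\rangle$ if and only if $n$ lies in the $\theta$-orbit of $2$, and this orbit is a non-recursive subset of $E$. The last claim follows from Lemma~\ref{lem:permutation}(2).
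\end{proof}

\subsection{Proof of Theorem~\ref{thm:membership}}

Let $\xi\colon G\to\Z$ send $a,b,t$ to $1$ and $z$ to $0$. In both HNN-extensions, $\xi$ maps the edge group isomorphically onto $\Z$. By Bass--Serre theory, $\ker(\xi)\cong K*\Z*\Z$. So $G\cong F_{m+1}\rtimes\Z$.

Put $K'=K^z$, so that $P^z=K'\rtimes\langle t\rangle$. By Britton's lemma,
\[
\langle Q,K'\rangle=Q*_{\langle t\rangle}P^z=\Big(\mathop{\ast}_{g\in Q/\langle t\rangle}gK'g^{-1}\Big)\rtimes Q,
\]
where $Q$ permutes the free factors as it permutes the cosets. The subgroup $H=\langle J,K'\rangle$ is therefore the semidirect product of $J$ with the free product of the factors indexed by the $J$-orbit of the trivial coset. As $J$ acts freely on this orbit, $H\cong J*K'$ is finitely generated and free. Fix $1\neq x\in K'$. Then $g_nxg_n^{-1}\in H$ if and only if $g_n\in J\langle t\rangle$. So membership in $H$ is undecidable.

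In the same way, $\langle J,K',g_nK'g_n^{-1}\rangle$ is isomorphic to $J*K'$ if $g_n\in J\langle t\rangle$, and to $J*K'*K'$ otherwise. These free groups have different ranks, and the rank can be read off from any finite presentation by abelianising. So $G$ is not effectively coherent.

(1) Put $a_3=z$, $a_2=a_3^{-1}a_3^a$ and $a_1=a_2^{-1}a_2^a$. Then $t=aa_2^{-1}$ and $b=a\cdot a_2a_1a_2^{-1}$. So the relation $ab=ba$ is equivalent to $a_1^a=a_1$. This is the hydra presentation with stable letter $a$.

(2) The cyclic word $uv^{-1}$ has length $180$. Each two-letter subword with a change of sign appears only once in it and its inverse. Two consecutive complete syllables of $u$ or $v$ determine their position. So a piece has at most three syllables, and length at most $27<180/6$. Thus $P$ satisfies $C'(1/6)$ and is torsion-free and hyperbolic. An HNN-extension of such a group along two maximal cyclic subgroups with no conjugate non-trivial elements is again torsion-free and hyperbolic \cite{BF96}. The subgroups $\langle a\rangle$, $\langle b\rangle$ and $\langle t\rangle$ are maximal cyclic, as $\xi$ sends their generators to $1$. Non-trivial powers of $a$ and $b$ are distinguished in the abelianisation of $P$, and those of $a$ and $t$ in the abelianisation of $Q$. So $Q$, and then $G$, is hyperbolic.\qed

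\end{document}
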